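\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{cl}[thm]{COROLLARY}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{proposition}[thm]{PROPOSITION}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Ba}{{\mathcal B}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xp}{x^\perp}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\err}{{\rm err}}
\newcommand{\one}{{\bf 1}}

\begin{document}
\title{\bf The excess charge of atoms in\\ strong magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the maximal number $N_c$ of electrons bound by a nucleus of charge $Z$ in a homogeneous magnetic field $B$, for the full many-body Pauli Hamiltonian. We prove that
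$N_c-Z\leq C(1+\min\{B^{5/12},Z^{1/5}B^{4/15}\})$
for all $Z\ge1$ and $B\geq0$. In particular, the ionization conjecture holds in every fixed magnetic field. For $4Z^2\leq B\leq cZ^3$ we prove a matching lower bound, so that the excess charge is of the exact order $Z^{1/5}B^{4/15}$. Thomas--Fermi theory gives the leading energy in this region but admits no negative ions. The excess charge comes from a dipole layer at the surface of the atom, which lowers the potential outside by an amount of order $B^{2/3}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Heavy atoms in a homogeneous magnetic field have been analysed to leading order by Lieb, Solovej and Yngvason \cite{LSYa,LSYb} for fermions, and by Baumgartner and Seiringer \cite{BS} for bosons. The role of statistics is particularly visible in negative ions. For every fixed value of $B/Z^2$, a bosonic atom holds an excess charge proportional to $Z$. A fermionic atom holds at least this much when $B\gg Z^3$, where both are governed by the same functional. For $B\ll Z^3$, however, fermions are described by Thomas--Fermi theories, and these have no negative ions. How large is the excess charge of a fermionic atom, as a function of $Z$ and $B$?

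We consider the Hamiltonian
\begin{equation}
H_N=\sum_{i=1}^N\Big(T_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad
T=\big[\sigma\cdot(-i\nabla+\tfrac12B\,e_3\times x)\big]^2,
\end{equation}
on $\bigwedge^NL^2(\R^3;{\mathbb C}^2)$, with real $Z\geq1$ and $B\geq0$. Its ground state energy $E(N)$ is non-increasing in $N$, and we put $E(0)=0$. The critical particle number is
\begin{equation}
N_c=N_c(Z,B)=\max\{N:\ E(N)<E(N-1)\}.
\end{equation}
The energy $E(N_c)$ is an eigenvalue, see \cite{AHS,S01}.

\bigskip
{\bf Without a magnetic field}, Lieb \cite{L84} proved $N_c<2Z+1$. Asymptotic neutrality was shown in \cite{LSST} and improved to $N_c-Z\leq CZ^{5/7}$ in \cite{FS,SSS}. The {\it ionization conjecture} $N_c\leq Z+C$ was proved in Hartree--Fock theory by Solovej \cite{Sol}, and for the Schr\"odinger Hamiltonian in the recent preprint \cite{OAI}.

{\bf With a magnetic field}, Seiringer \cite[Theorem 2]{S01} extended Lieb's argument. His result implies
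\begin{equation}\label{seir}
N_c\leq CZ\big(1+[\ln(B/Z^3)]_+^2\big),
\end{equation}
and Nam \cite{Nam} improved its leading constant for $B\ll Z^3$. Ivrii \cite{Iv} derived bounds on $N_c-Z$ from semiclassical energy asymptotics. All these bounds grow with $Z$ when $B$ is fixed. In the other direction, $\liminf N_c/Z\geq2$ if $Z\to\infty$ and $B/Z^3\to\infty$ \cite{LSYa}. The computations of \cite{JY} show a negative ionization that increases with $B$.

A {\bf heuristic argument} suggests the answer. In the lowest Landau band, a Fermi energy $W$ corresponds to a density $BW^{1/2}$, and hence to a screening length $a$ with $W/a^2\sim BW^{1/2}$. Near the edge of the atom $W$ tends to zero. Thomas--Fermi theory fails when $a$ reaches the wavelength $W^{-1/2}$, that is, for $W\sim B^{2/3}$ and $a\sim B^{-1/3}$. Electrons tunnel out of this layer and create a potential step of height $W$, like the work function of a metal. A metal ball of radius $R$ and work function $W$ can be charged up to $RW$. Inserting the Thomas--Fermi radius, we are led to
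\begin{equation}\label{RW}
R=\min\{1,\,B^{-1/4},\,Z^{1/5}B^{-2/5}\},\qquad W=1+B^{2/3},
\end{equation}
and to the prediction $N_c-Z\sim RW$. We prove the upper bound for all values of the parameters.

\begin{thm}[Upper bound on the excess charge]\label{upper}
There is a constant $C$ such that, for all $Z\geq1$ and $B\geq0$,
\begin{equation}
N_c(Z,B)\leq Z+C\big(1+\min\{B^{5/12},\,Z^{1/5}B^{4/15}\}\big).
\end{equation}
\end{thm}

Thus the ionization conjecture is true in every fixed field. For a range of strong fields we also prove the reverse inequality.

\begin{thm}[Exact order of the excess charge]\label{lower}
There are constants $c,C>0$ such that, whenever $4Z^2\leq B\leq cZ^3$,
\begin{equation}
c\,Z^{1/5}B^{4/15}\leq N_c(Z,B)-Z\leq C\,Z^{1/5}B^{4/15}.
\end{equation}
\end{thm}

In other words, $N_c/Z-1$ is of order $(B/Z^3)^{4/15}$. This is the law by which a fermionic atom approaches the bosonic behavior. We expect Theorem \ref{upper} to be sharp also for $1\ll B<4Z^2$, but we do not prove this. For $B\geq Z^3$ it is a consequence of (\ref{seir}), and it is not sharp for $B\gg Z^3$.

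\bigskip
The proofs rest on three {\bf principles}.
\begin{enumerate}
\item[(i)] Outside the atom the screened potential is negative, of order $W$. Otherwise the weakly bound states would have tails too long for a bounded potential.
\item[(ii)] Only $O(1/R)$ electrons lie outside a ball of radius $CR$.
\item[(iii)] The electrons in this ball cannot push the screened potential below $-CW$.
\end{enumerate}
We prove (i) in the density matrix theory of \cite{LSYa}, and (ii) and (iii) directly for the many-body ground state.

For (ii) and (iii) we take three ideas from \cite{OAI}: replacing electrons locally in a state that minimizes over all particle numbers, conditioning on noisy observations of the positions, and coarsening these observations from scale to scale. The iteration of screened potentials goes back to \cite{Sol}. The argument of \cite{OAI} propagates a Thomas--Fermi subsolution, using the convexity of the relation $\rho\sim\Phi_+^{3/2}$. In a strong field this relation becomes $\rho\sim B\Phi_+^{1/2}$, which is not convex, and we have to reach the layer where it ceases to hold. We propagate a linear lower bound on the potential instead, and improve it by the maximum principle. No result of \cite{OAI} is assumed.

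Section \ref{secdm} deals with density matrix theory, Section \ref{secsize} with the size of the atom, and Section \ref{secover} with overscreening. The two theorems are deduced in Section \ref{seccrit}. Of Section \ref{secdm}, the proof of Theorem \ref{upper} needs only (\ref{harnack}) and Lemma \ref{absorb}.

Positive constants independent of $Z$ and $B$ are denoted by $c$ and $C$. We write $f\lesssim g$ for $f\leq Cg$, and $f\asymp g$ if also $g\lesssim f$. The open ball is $\Ba(x,r)$, and $D(f,g)=\frac12\iint f(x)g(y)|x-y|^{-1}$.

\section{Density matrix theory}\label{secdm}

\subsection{Definitions and basic properties}

Write $x=(\xp,z)$ and let $0<B\leq Z^3$. The density matrix functional is
\begin{equation}
{\mathcal E}^{\rm DM}[\Gamma]=\int\Tr[-\partial_z^2\Gamma_{\xp}]\,d^2\xp-\int\frac Z{|x|}\rho_\Gamma+D(\rho_\Gamma,\rho_\Gamma),
\end{equation}
where $0\leq\Gamma_{\xp}\leq B/2\pi$ acts on $L^2(\R)$ and $\rho_\Gamma(x)=\Gamma_{\xp}(z,z)$. We use two results of \cite{LSYa} (Theorems 4.3 and 1.1; see also \cite[Sect.~2]{HS}). Under the condition $\int\rho_\Gamma\leq\lambda Z$ there is a minimizer. The minimum, divided by $Z^3$, depends only on $\lambda$ and $B/Z^3$, and is the limit of $E(\lambda Z)/Z^3$ as $Z\to\infty$ with these parameters fixed.

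By (\ref{seir}) this limit is constant for $\lambda\geq C$. Hence there is an unconstrained minimizer $\Gamma$, with energy $E^{\rm DM}$ and with $\int\rho^{\rm DM}\leq CZ$. Its density $\rho^{\rm DM}$ is unique by strict convexity of $D$, so it is axially symmetric and even in $z$. Let $\Phi^{\rm DM}=Z/|x|-\rho^{\rm DM}*|x|^{-1}$ and $h_{\xp}=-\partial_z^2-\Phi^{\rm DM}(\xp,\cdot)$. Since $\Gamma$ also minimizes the linearized functional,
\begin{equation}\label{EL}
\one(h_{\xp}<0)\leq\frac{2\pi}B\Gamma_{\xp}\leq\one(h_{\xp}\leq0)
\end{equation}
for almost every $\xp$. Consequently
\begin{equation}\label{dual}
E^{\rm DM}=-\frac B{2\pi}\int\Tr[h_{\xp}]_-\,d^2\xp-D(\rho^{\rm DM},\rho^{\rm DM}).
\end{equation}

{\bf Scaling.} In the rest of this section we measure lengths in units of $(2B)^{-1/3}$ and energies in units of $(2B)^{2/3}$. The potential, now called $\varphi$, vanishes at infinity and satisfies
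\begin{equation}
\Delta\varphi=\varrho-4\pi\zeta\delta,\qquad\zeta=Z(2B)^{-1/3},\qquad\int\varrho\lesssim\zeta .
\end{equation}
On almost every field line, $\varrho$ is the density of an operator between $\one(h<0)$ and $\one(h\leq0)$, where $h=-\partial_z^2-\varphi$. Pointwise statements about $\varrho$ are meant almost everywhere.

The corresponding {\bf Thomas--Fermi potential} $u$ solves the same equation with $\sqrt u/\pi$ in place of $\varrho$ \cite{Kad,LSYb}. With $r=|x|$, it has the form $u=v(r)/r$, where
\[
v''=\sqrt{rv}/\pi,\qquad v(0)=\zeta,\qquad v(R_0)=v'(R_0)=0,
\]
and $v>0$ exactly for $r<R_0$. By scaling, $R_0$ is a constant times $\zeta^{1/5}$. Put $d=(R_0-r)_+$. Multiplying the equation by $v'$ and integrating from $R_0$ gives
\begin{equation}\label{TF}
v\asymp R_0d^4,\qquad-v'\asymp R_0d^3,\qquad d^2v''/v\to12\quad\text{as }d/R_0\to0 .
\end{equation}

\begin{thm}[The potential outside the atom is negative]\label{dmthm}
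For $\zeta\geq C$, the mean of $\varphi$ over the sphere of radius $2R_0$ is at most $-c$.
\end{thm}

By Newton's theorem this means, in the original units, that for $B\leq cZ^3$
\begin{equation}\label{dmexcess}
\int\rho^{\rm DM}(x)\min\{1,R'/|x|\}\,dx\geq Z+cZ^{1/5}B^{4/15},\qquad R'\asymp Z^{1/5}B^{-2/5}.
\end{equation}

\subsection{Local estimates}

We often use Harnack's inequality with a source. If $f\geq0$ and $|\Delta f|\leq A$ on $\Ba(x,2t)$, then
\begin{equation}\label{harnack}
f+t|\nabla f|\lesssim f(x)+At^2\qquad\text{on }\Ba(x,t).
\end{equation}
If also $|\nabla\Delta f|\leq A/t$, the same bound holds for $t^2|\nabla^2f|$. The ratio $2$ of the radii may be replaced by any fixed number greater than one.

\begin{lem}[Sources near an absorbing set]\label{absorb}
Let $\Omega\subset\R^3$ be bounded and open, and let $0<b\leq a$. Let $F$ be a nonempty set such that $\Ba(x,b)\cap\Omega=\emptyset$ for all $x\in F$. If $f\in C(\overline\Omega)$ satisfies $f\leq0$ on $\partial\Omega$ and $-\Delta f\leq Ae^{-\dist(x,F)/a}$ in $\Omega$, then $f\lesssim(a/b)^3Aa^2$.
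\end{lem}

\begin{proof}
For $k\geq1$ let $F_k=\{\dist(\cdot,F)\leq ka\}$, and let $f_k\in H^1_0(\Omega)$ solve $-\Delta f_k=\one_{F_k}$. Extended by zero, it satisfies $-\Delta f_k\leq1$ in $\R^3$. By the maximum principle its supremum $m_k$ equals its supremum on $F_k$. The mean value inequality on balls of radius $3ka$ centered in $F_k$ gives
$m_k\leq(1-(b/3ka)^3)m_k+Ck^2a^2$. Thus $m_k\lesssim k^5(a/b)^3a^2$. Finally, $f\leq A\sum_ke^{1-k}f_k$.
\end{proof}

\begin{lem}[The density in one dimension]\label{oned}
Let $h=-\partial_z^2-V$ with $V$ bounded, and let $\varrho$ be the density of an operator between $\one(h<0)$ and $\one(h\leq0)$. Let $U\geq0$ and $I=(-w,w)$.
\begin{enumerate}
\item[(a)] If $V\leq U$ on $I$, then $\varrho(0)\lesssim\sqrt U+1/w$.
\item[(b)] If $V\leq-U$ on $I$, then $\varrho(0)\lesssim w^{-1}e^{-w\sqrt U/2}$.
\item[(c)] If $|V-U|\leq\eps U$ on $I$ and $w\sqrt U\geq1/\eps\geq2$, then
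$|\varrho(0)-\sqrt U/\pi|\lesssim\sqrt U\,\eps\ln(1/\eps)$.
\end{enumerate}
The constants do not depend on $V$.
\end{lem}

\begin{proof}
(a) Put $k=\sqrt U+1/w$. Let $f$ be a real eigenfunction with non-positive eigenvalue and $f(0)>0$. On the side towards which $f$ does not initially decrease, Sturm's comparison gives $f(z)\geq f(0)\cos(\sqrt Uz)$ for $|z|\leq1/k$. Hence
$|f(0)|\leq2k(|\int_0^{1/k}f|+|\int_{-1/k}^0f|)$. Now sum the squares and use Bessel's inequality.

(b) Each such eigenfunction satisfies $(f^2)''\geq2Uf^2$ on $I$. Combine this with (a) at the points $\pm w/2$.

(c) Let $G(\lambda)$ be the kernel of $(h-\lambda)^{-1}$ at $(0,0)$, and let $G_0$ be the same quantity for $V\equiv U$. For $t\geq\eps U$ put $k=\sqrt{U+it}$ and $g=ie^{ik|z|}/2k$. Then ${\rm Im}\,k\geq t/2|k|$ and $\|g\|^2\leq1/(|k|t)$. Let $\chi$ be a smooth cutoff supported in $I$ and equal to one on $I/2$. Then $(h-it)\chi g=\delta+\gamma$, where
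\[
\|\gamma\|\lesssim\Big(\eps U+\frac{|k|}we^{-w\,{\rm Im}\,k/2}\Big)\|g\|
\lesssim\Big(\eps U+\frac{|k|^2}{w^2t}\Big)\|g\|\lesssim\eps U\|g\|.
\]
Since $G(it)-G_0(it)=-\int\chi g\gamma+\int\gamma\,(h-it)^{-1}\gamma$, we obtain
\begin{equation}\label{green}
|G(it)-G_0(it)|\lesssim\frac{\eps U}{t\sqrt{U+t}} .
\end{equation}
By Pleijel's formula \cite{Pl}, $\varrho(0)$ differs from $\frac i{2\pi}\int G(\lambda)d\lambda$ by at most $C\eps U|G(i\eps U)|$. Here the contour runs from $i\eps U$ to $-i\eps U$ and passes to the left of the spectrum. We choose it along the imaginary axis and a large half circle. The half circle does not contribute to the integral of $G-G_0$ in the limit, because $V$ is bounded. The same formula for $G_0$ and (\ref{green}) give the claim.
\end{proof}

Part (a) and $\varphi\leq\zeta/r$ imply
\begin{equation}\label{crude}
\varrho\lesssim\sqrt{\zeta/r}+1/r .
\end{equation}
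In particular, $\varphi$ is $C^1$ away from the origin. Define $\err(U,r)=U^{1/6}+U^{5/18}r^{-4/9}+r^{-1}$.

\begin{cl}[Local Thomas--Fermi law]\label{local}
Let $U,K_0\geq1$ and $\lambda=\min\{|x|/2,U^{1/4}\}$. Suppose that $\varphi\leq K_0U$ on $\Ba(x,\lambda)$ and $\varphi(x)\geq-K_0U$. Then
\begin{align}
|\varrho(x)-\sqrt{\varphi(x)}/\pi|&\leq C(K_0)\,\err(U,|x|)&&\text{if }\varphi(x)\geq U/K_0,\label{loc1}\\
\varrho(x)&\leq C\sqrt{U/K_0}+C(K_0)\,\err(U,|x|)&&\text{if }\varphi(x)\leq U/K_0.\label{loc2}
\end{align}
\end{cl}

\begin{proof}
Lemma \ref{oned}(a) and (\ref{harnack}), applied to $K_0U-\varphi$, give $|\nabla\varphi|\leq C(K_0)U/\lambda$ on $\Ba(x,\lambda/4)$. Now (\ref{loc2}) follows from (a) with $w=\lambda/C(K_0)$. If $\lambda\sqrt U\leq C(K_0)$, both terms on the left of (\ref{loc1}) are at most $C(K_0)/\lambda$. Otherwise use (c) with $w=\lambda(\lambda\sqrt U)^{-1/2}$ and $\eps=C(K_0)w/\lambda$, and note that $\eps\ln(1/\eps)\lesssim\eps^{8/9}$.
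\end{proof}

\subsection{The position of the surface}

\begin{proposition}[Comparison with Thomas--Fermi theory]\label{surface}
For large $\zeta$,
\begin{gather}
|\varphi-u|\lesssim(1+d)^3,\qquad|\nabla(\varphi-u)|\lesssim(1+d)^2\qquad\text{for }r\geq R_0/4,\label{surf1}\\
\varphi\leq C(r-R_0)^{-2}\qquad\text{for }r>R_0 .\label{surf2}
\end{gather}
\end{proposition}

\begin{proof}
On $(0,R_0)$ let ${\mathcal L}=-\partial_r^2+v''/2v$. The equation for $v$ gives ${\mathcal L}(-v')=v''/2r\geq cd^2$. Moreover, ${\mathcal L}d^{8/3}=(d^2v''/2v-40/9)d^{2/3}$. By (\ref{TF}), the last bracket exceeds one for $d\leq cR_0$. For large $R_0$, the function $\omega=-v'+R_0d^{8/3}$ therefore satisfies
\begin{equation}\label{omega}
{\mathcal L}\omega\geq R_0d^{2/3}.
\end{equation}
Extended by zero, $v$ and $\omega$ are $C^2$ on $(0,\infty)$. We also have
\begin{equation}\label{errb}
\err(U,r)\lesssim R_0d^{2/3}/r\qquad\text{if }U\lesssim R_0d^4/r,\ d\geq1 .
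\end{equation}

{\it Step 1: An upper barrier.} Let $u_+=(v+K\omega)/r$. We claim that $\varphi\leq u_++K'$ for large constants $K$ and $K'\geq K^4$, when $R_0\geq K'$. The difference $\varphi-u_+$ tends to $-\infty$ at the origin and to $0$ at infinity. Suppose it has a maximum $m>K'$ at $x_0$. Since $u_++m\asymp R_0d^4/r+m$, estimate (\ref{loc1}) applies near $x_0$ with $U=\varphi(x_0)$ and with $K_0$ independent of $K$ and $K'$.

From $\sqrt{1+s}\geq1+s/2-s^2/8$ we get, for $d\geq d_0(K)\geq K$,
\[
r\big(\sqrt{u_+}/\pi-\Delta u_+\big)\geq K{\mathcal L}\omega-CK^2R_0\geq\tfrac12KR_0d^{2/3}.
\]
The function $(\sqrt U/\pi-C\,\err(U,r))_+$ is increasing in $U$. If $d(x_0)\geq d_0$, then (\ref{errb}) gives $\varrho>\Delta u_+$ near $x_0$, provided $K$ is large. If $d(x_0)<d_0$, then $\Delta u_+\leq C(K)<\sqrt{K'}/2\pi\leq\varrho$ near $x_0$, provided $K'$ is large. Both conclusions are impossible at a maximum.

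{\it Step 2: A uniform lower bound.} Let $-m=\inf\varphi$, and suppose that $m$ is large. By (\ref{crude}) and $\int\varrho\lesssim\zeta$, the potential of the electrons is at most $CR_0^4$. So $m\lesssim R_0^4$, and $\varphi(x)\leq0$ implies $|x|\geq cR_0$. For such $x$ put $S(t)=\sup_{\Ba(x,t)}(\varphi+m)$. Lemma \ref{oned}(a) and (\ref{harnack}) give, for $t\leq cR_0/8$,
\[
S(t)\leq C\big(m+t^2\sqrt{S(4t)}+t\big)\leq4^{-5}S(4t)+C(m+t^4).
\]
Starting from $S(cR_0/2)\lesssim R_0^4$ we obtain $S(t)\lesssim m+t^4$. Hence $|\nabla\varphi|\lesssim m/a$ on $\Ba(x,a)$, with $a=c'm^{1/4}$.

The sets $\Omega=\{\varphi<-m/2\}$ and $F=\{\varphi=-m/4\}$ are therefore at distance at least $ca$. By Lemma \ref{oned}(b), $\varrho\lesssim a^{-1}e^{-\dist(x,F)/a}$ on $\Omega$. Lemma \ref{absorb}, applied to $-\varphi-m/2$, gives $m\lesssim a$. Thus $\varphi\geq-C$.

{\it Step 3: A lower barrier.} Let $u_-=(v-K\omega)_+/r$, with a new large constant $K$. Where $u_->0$ we have $d\geq cK$, and by (\ref{omega})
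\[
\Delta u_-\geq\frac{\sqrt u}\pi\Big(1-\frac{K\omega}{2v}\Big)+\frac{KR_0d^{2/3}}r
\geq\frac1\pi\max\{\sqrt{u_-},\tfrac12\sqrt u\}+\frac{KR_0d^{2/3}}r .
\]
If $\inf(\varphi-u_-)<\inf\varphi$, the first infimum is attained at a point where $u_->0$ and $\varphi<u_-$. By Steps 1 and 2, Corollary \ref{local} applies there with $U=u$ and a large $K_0$ independent of $K$. In both of its cases, it gives $\varrho<\Delta u_-$ near that point if $K$ is large. This is impossible at a minimum, so $\varphi\geq u_--C$.

We have shown $|\varphi-u|\lesssim(1+d)^3$ for $r\geq R_0/8$. Corollary \ref{local} now gives $|\Delta(\varphi-u)|\lesssim1+d$ there. The interior gradient estimate on balls of radius $(1+d)/10$ completes the proof of (\ref{surf1}).

{\it Step 4: Decay outside.} Fix $x$ with $|x|>R_0$ and $\varphi(x)>0$, and let $\Ba=\Ba(x,|x|-R_0)$. Let $x_1$ maximize $\varphi\,\dist(\cdot,\partial\Ba)^2$ on $\Ba$. Put $S=\varphi(x_1)\leq C$ and $t=\frac12\dist(x_1,\partial\Ba)$. It suffices to bound $St^2$, so suppose that this number is large. On $\Ba(x_1,t)$ we have $\varphi\leq4S$. Testing $\Delta\varphi=\varrho$ with $\varphi_+$ times a squared cutoff gives
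\begin{equation}\label{cacc}
\int_{\Ba(x_1,t/2)}\big(|\nabla\varphi_+|^2+\varrho\varphi_+\big)\lesssim S^2t .
\end{equation}
Since $\varphi_+$ is subharmonic, $\varphi\geq S/2$ on at least one eighth of $\Ba(x_1,t/4)$.

Fix a small $\eps$ and put $w=2/(\eps\sqrt S)\ll t$. Consider the points of $\Ba(x_1,t/4)$ for which $\varphi_+$ varies by more than $\eps S/2$ within vertical distance $w$. By (\ref{cacc}) they have measure at most $C(\eps)t/S\ll t^3$. Lemma \ref{oned}(c) therefore gives $\varrho\varphi_+\geq cS^{3/2}$ on a set of measure $ct^3$. Now (\ref{cacc}) yields $t^2\lesssim\sqrt S\lesssim1$, a contradiction.
\end{proof}

\subsection{The tails of the weakly bound states}

We consider the field lines with $s=|\xp|\in[R_0/3,R_0/2]$. On each of them let $t=z-z_0(s)$ be the height above the surface, where $z_0(s)=(R_0^2-s^2)^{1/2}$. Then $d\asymp|t|$ for $0\leq z\leq z_0$. For $t\geq0$, Proposition \ref{surface} and Lemma \ref{oned}(a) give
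\begin{equation}\label{ext}
|\varphi|+|\nabla\varphi|+\varrho\leq C,\qquad\varphi\leq C(1+t)^{-2}.
\end{equation}
We write $\langle\,\cdot\,\rangle$ for the average over $\xp$ at fixed $t$, with a probability density $R_0^{-2}b(s/R_0)$. Here $b\in C_c^\infty(\frac13,\frac12)$ is fixed.

For $e<0$ let $f=f_{s,e}$ be the real solution of $hf=ef$ that decays as $z\to+\infty$, normalized by $f^2+f'^2=1$ at $t=0$. The next lemma is a form of spectral averaging, in which $s$ plays the role of a boundary condition.

\begin{lem}[Averaging over the field lines]\label{average}
There is $c>0$ such that, for each fixed $\kappa_0\in(0,1)$,
\begin{equation}
\langle\varrho\rangle(t)\geq c\int_{-1}^{-\kappa_0^2}\langle f^2\rangle(t)\,de-o(1)
\end{equation}
as $\zeta\to\infty$, uniformly for $t$ in bounded subsets of $[0,\infty)$.
\end{lem}

\begin{proof}
Let $e\in[-1,-\kappa_0^2]$. By (\ref{ext}), $|f|\leq C(\kappa_0)\exp(-\kappa_0t/2)$ for $t\geq0$. The potentials obeying (\ref{ext}) form a compact set for locally uniform convergence, and $f(t)^2$ is continuous on it. So $s\mapsto f_{s,e}(t)^2$ is equicontinuous, uniformly in $\zeta$, $e$ and bounded $t$.

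For $0\leq z\leq z_0-C$ put $k=\sqrt{\varphi+e}\asymp d^2$, and write $f=Ak^{-1/2}\sin\vartheta$, $f'=Ak^{1/2}\cos\vartheta$. Then
\[
\vartheta'=k+\frac{k'}{2k}\sin2\vartheta,\qquad(\ln A)'=-\frac{k'}{2k}\cos2\vartheta .
\]
By (\ref{surf1}), $k'/k=\partial_zu/2u+O(d^{-2})$. The first term is $O(d^{-1})$, with derivative $O(d^{-2})$. Since $\cos2\vartheta=(\sin2\vartheta)'/2k+O(d^{-3})$, integration by parts shows that $A\asymp1$. Again by (\ref{surf1}), $-\partial_s\varphi\asymp d^3$ for $d\geq C$, where $\partial_s$ is taken at fixed $z$. For large $\zeta$ it follows that
\begin{equation}\label{speed}
-\int_0^\infty\partial_s\varphi\,f^2\,dz\asymp\int_0^{z_0-C}d\,\sin^2\vartheta\,dz\asymp R_0^2,
\end{equation}
with constants independent of $\kappa_0$.

The integral on the left equals $f'\partial_sf-f\partial_sf'$ at $z=0$. The vector $(R_0^2f,f')$ at $z=0$ has length of order $R_0$, so it rotates with angular velocity of order $R_0^2$ as $s$ varies. Since $\varphi$ is even in $z$, the number $e$ is an eigenvalue whenever a component of this vector vanishes. The set $\Sigma_e$ of those $s$ for which $e$ is an eigenvalue thus has gaps of length at most $CR_0^{-2}$.

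Let $f_n$ be the normalized eigenfunctions and $e_n(s)$ the eigenvalues. When $e_n\in[-1,-\kappa_0^2]$, the Feynman--Hellmann formula and (\ref{speed}) give $e_n'>0$ and $f_n^2/e_n'\asymp R_0^{-2}f^2$. Changing variables from $s$ to $e_n$ in each term of $\varrho\geq\sum f_n^2$, we obtain
\[
\langle\varrho\rangle(t)\geq c\int_{-1}^{-\kappa_0^2}R_0^{-2}\sum_{s\in\Sigma_e}\frac{2\pi s}{R_0^2}\,b(s/R_0)f_{s,e}(t)^2\,de .
\]
The bound on the gaps and equicontinuity complete the proof.
\end{proof}

We will only control the average of $\varphi$ over the field lines. For this reason we need a bound on the decay of $f$ that is linear in $\varphi$.

\begin{lem}[Rate of decay]\label{decay}
Let $e=-\kappa^2\geq-1$, and let $m$ be the number of zeros of $f$ in $t>0$. For $1\leq t\leq1/\kappa$,
\begin{equation}
\tfrac12\ln\big(f^2+t^2f'^2\big)\geq\int_1^t\tau\varphi(\tau)\,d\tau-C(m+1).
\end{equation}
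\end{lem}

\begin{proof}
Write $f=t^{1/2}y(\ln t)$. Then $y''=py$, with $p=\frac14+t^2(\kappa^2-\varphi)$. By (\ref{ext}), $p\geq-k^2$ for a constant $k\geq1$. Put $ky=A\sin\vartheta$ and $y'=A\cos\vartheta$, so that
$(\ln A)'=k^{-1}(p+k^2)\sin\vartheta\cos\vartheta$ and $\vartheta'=k-k^{-1}(p+k^2)\sin^2\vartheta$. These give the identity
\[
(\ln A)'+p+\frac14+\Big(k-\frac1{4k}\Big)\vartheta'=(p+k^2)\Big(\cos\vartheta+\frac{\sin\vartheta}{2k}\Big)^2\geq0 .
\]
Integrate it from $0$ to $\ln t$. The angle increases by at most $\pi(m+1)$. Moreover $f^2+t^2f'^2\asymp tA^2$, and $A\asymp1$ at $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dmthm}]
Suppose that, along a sequence $\zeta\to\infty$, the spherical mean of $\varphi$ at radius $2R_0$ is at least $-o(1)$. Since $r$ times the mean is decreasing, the same holds for all radii in $[R_0,2R_0]$. In the coordinates $(\xp,t)$,
\[
\Delta=(1+|\nabla z_0|^2)\partial_t^2-2\nabla z_0\cdot\nabla_\perp\partial_t-(\Delta z_0)\partial_t+\Delta_\perp .
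\]
We divide $\Delta\varphi=\varrho$ by $1+|\nabla z_0|^2$, average, and integrate by parts in $\xp$. Each transverse derivative produces a factor $1/R_0$. With $t_1=\sqrt{R_0}$, we find a function $F$ on $[0,4t_1]$ such that
\[
F=\langle\varphi\rangle+o(1),\qquad F''\asymp\langle\varrho\rangle .
\]
Since $F$ is convex and bounded, and $\varrho\leq C$,
\begin{equation}\label{moment}
\int_0^{t_1}(1+t)\langle\varrho\rangle\,dt\leq C .
\end{equation}
On the shell $ct_1\leq r-R_0\leq2t_1$ we have $\varphi\leq o(1)$, while the mean of $\varphi$ is at least $-o(1)$. So the mean of $|\varphi|$ is $o(1)$, and $F\geq-o(1)$ at some point of $[t_1,2t_1]$. Since $F(4t_1)\leq o(1)$, convexity gives
\begin{equation}\label{meanpos}
\langle\varphi\rangle(t)\geq-o(1)\qquad\text{for }0\leq t\leq t_1 .
\end{equation}

Fix an integer $J$ and put $\kappa_0=4^{-J-1}$. For $e=-1$ the number $m$ of zeros is bounded, by (\ref{ext}). As $e$ increases, zeros enter only through $t=0$, where $(f,f')$ rotates with angular velocity $\int_0^\infty f^2dt$. Lemma \ref{average}, the exponential decay of $f$, and (\ref{moment}) imply
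\[
\langle m\rangle\leq C+\frac1\pi\int_{-1}^{-\kappa_0^2}\int_0^\infty\langle f^2\rangle\,dt\,de\leq C+o(1)
\]
for all $e\in[-1,-\kappa_0^2]$, with $C$ independent of $J$.

Lemma \ref{decay}, (\ref{meanpos}) and Jensen's inequality now give $\langle f^2+t^2f'^2\rangle\geq c$ for $1\leq t\leq|e|^{-1/2}$. Since $\varphi+e\leq Ct^{-2}$, integration by parts shows $\int_{2\tau}^{3\tau}t^2f'^2\lesssim\int_\tau^{4\tau}f^2$. Hence $\int_\tau^{4\tau}\langle f^2\rangle\geq c\tau$ if $\tau\geq1$ and $\kappa_0^2\leq|e|\leq(4\tau)^{-2}$. By Lemma \ref{average},
\[
\int_\tau^{4\tau}t\,\langle\varrho\rangle\,dt\geq c-o(1)\qquad\text{for }\tau=1,4,\dots,4^{J-1}.
\]
For large $J$ this contradicts (\ref{moment}).
\end{proof}

\section{The size of the atom}\label{secsize}

We return to the original units. In this section and the next, $B\leq Z^3$, $N=N_c$, and $\Psi$ is a normalized ground state of $H_N$. Then $N\lesssim Z$, $R\geq\min\{1,B^{-1/3}\}$, and $E(n)\geq E(N)$ for all $n\geq0$. As in \cite{OAI}, a {\it $\delta$-state} is a normalized $N$-particle state with energy at most $E(N)+\delta$. The positions $X=(x_1,\dots,x_N)$ are random variables in such a state, and $\|\cdot\|_2$ is the root mean square.

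We use the magnetic Lieb--Thirring inequality \cite{LSYb}. For $0\leq\gamma\leq1$ and $V\geq0$,
\begin{equation}\label{LT}
\Tr[(T-V)\gamma]\geq-C\int P(V),\qquad P(V)=BV^{3/2}+V^{5/2}.
\end{equation}
Equivalently, $\Tr[T\gamma]\geq c\int\rho_\gamma\tau(\rho_\gamma)$, where $\tau(\rho)=\min\{\rho^{2/3},\rho^2/B^2\}$.

\subsection{Observing and replacing electrons}

The two lemmas of this subsection are magnetic versions of constructions in \cite{OAI}. A {\it noise} is a vector $\xi\in\R^{3N}$ with independent components of density $q(t)={\rm const.}\exp(-1/(1-t^2))$ on $(-1,1)$. The odd function $s=-q'/q$ has finite moments of all orders. Noises are independent of each other and of $X$.

\begin{lem}[The cost of an observation]\label{observe}
Let $X$ have the law given by $\Psi$. Let $Y=X+\ell\xi+\xi'$, where $\xi$ is a noise and $\xi'$ is a linear combination of further noises. Let $A$ be an event determined by $Y$, invariant under permutations of the particles, with probability $p>0$. Then the law of $X$ conditioned on $A$ is that of a $\delta$-state with $\delta\leq C_\eps\ell^{-2}p^{-\eps}$, for every $\eps\in(0,1)$.
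\end{lem}

\begin{proof}
Let $F(X)=\Pb(A\,|\,X)$. For a unit vector $v\in\R^{3N}$ we have $v\cdot\nabla F=\ell^{-1}\Ex[\one_A\sum_\alpha v_\alpha s(\xi_\alpha)\,|\,X]$. By Khintchine's inequality, all moments of this sum are bounded independently of $N$ and $v$. H\"older's inequality gives $|\nabla F|\leq C_\eps\ell^{-1}F^{1-\eps/2}$. The function $\sqrt{F/p}\,\Psi$ is antisymmetric and has the required law. Since $\Psi$ is an eigenfunction, its energy exceeds $E(N)$ by
$p^{-1}\Ex|\nabla\sqrt F|^2\leq C_\eps\ell^{-2}p^{-1}\Ex F^{1-\eps}\leq C_\eps\ell^{-2}p^{-\eps}$.
\end{proof}

A {\it cutoff} is a function $0\leq\chi\leq1$ such that $\chi$ and $\theta=\sqrt{1-\chi^2}$ are Lipschitz. Given $X$, we {\it mark} each electron independently with probability $\chi(x_i)^2$. Let $V$ be the potential of the nucleus and the unmarked electrons. Fix a smooth radial $g$, supported in the unit ball, with $\int g^2=1$. Put $g_h=h^{-3/2}g(\cdot/h)$.

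\begin{lem}[Replacing the marked electrons]\label{replace}
Consider a $\delta$-state with one-particle density matrix $\gamma$. Let $\mu\geq0$ be a measure of bounded mass $k$ that depends on the set of marked positions. Suppose that $\chi=1$ within distance $h$ of its support, and let $\mu_h=\mu*g_h^2$. Then
\begin{multline}\label{repl}
\Tr[T\chi\gamma\chi]+\Ex\Big[-\sum_{i\ {\rm marked}}V(x_i)+\sum_{i<j\ {\rm marked}}\frac1{|x_i-x_j|}\Big]\\
\leq\delta+\Ex\sum_i\big(|\nabla\chi|^2+|\nabla\theta|^2\big)(x_i)\\
+\Ex\Big[-\int V\mu_h+D(\mu_h,\mu_h)+Ck\big(h^{-2}+\tau(k/h^3)\big)\Big].
\end{multline}
\end{lem}

\begin{proof}
The projection $\Pi=\one(T\leq U)$ has constant density $\rho_U\geq cP(U)/U$. For $U=C\tau(k/h^3)$ we have $\rho_U\geq\sup\mu_h$. Then
\[
\gamma'=\rho_U^{-1}\int g_h(\cdot-y)\,\Pi\,g_h(\cdot-y)\,d\mu(y)
\]
satisfies $0\leq\gamma'\leq1$, has density $\mu_h$, and has kinetic energy at most $k(U+Ch^{-2})$. Occupying its eigenfunctions independently gives a mixture of Slater determinants with repulsion at most $D(\mu_h,\mu_h)$.

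Apply the IMS formula to the $\delta$-state, with the partition of unity $\prod_{i\in I}\chi(x_i)\prod_{i\notin I}\theta(x_i)$, $I\subset\{1,\dots,N\}$. Fix $I$, and fix the positions and spins of the electrons in $I$. What remains is an antisymmetric function of the other variables, which vanishes where $\theta$ does. Its antisymmetrized product with any of the Slater determinants has energy at least $E(N)$. There is no exchange term between the two factors, since their supports are disjoint. Averaging over the determinants and the fixed data gives (\ref{repl}).
\end{proof}

\subsection{The screened potential}

We count the electrons outside a ball in two ways:
\[
n(r)=\#\{i:|x_i|\geq r\},\qquad m(r)=\sum_{|x_i|\geq r}\frac r{|x_i|}.
\]
Note that $m(r)/r$ is non-increasing. Let $V_r(x)=Z/|x|-\sum_{|x_j|<r}|x-x_j|^{-1}$, and let $\overline V_r$ be its conditional expectation, given the set of positions in $\{|x|\geq r\}$. For fixed $r$ and $0<d\leq1$ define
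\[
S_d=\sup\big\{|x|\,[\overline V_{r(1+d)}(x)]_+:\ |x|\geq r(1+2d)\big\}\in[0,Z].
\]
By the maximum principle for the Kelvin transform, the supremum is attained on the sphere $|x|=r(1+2d)$.

\begin{lem}[Bound on the screened potential]\label{screen}
In a $\delta$-state let $\nu\geq\|m(r)\|_2+1/r+\sqrt{r\delta}$. Suppose that $\nu\geq r^{-3}$ or $r\geq\min\{B^{-1/4},Z^{1/5}B^{-2/5}\}$. Then $\|S_d\|_2\lesssim d^{-12}\nu$.
\end{lem}

\begin{proof}
We have $\tau(\rho)\leq\min\{\rho^{2/3},\rho B^{-1/2},\rho^2B^{-2}\}$. Under either hypothesis this gives $k\tau(k/r^3)\leq(k^2+\nu^2)/r$ for $0\leq k\leq Z$.

Let $\chi$ rise from $0$ at radius $r(1+d/2)$ to $1$ at radius $r(1+d)$. Then $V_{r(1+d)}\leq V\leq V_{r(1+d/4)}$. The upper bound implies
$\Ex\sum_{\rm marked}V(x_i)\leq\Ex[S_{d/4}m(r)]/r$.
Let $\mu$ be a point mass $k=\eps S_d$ at a point where the supremum $S_d$ is attained, and let $h=dr$. The lower bound on $V$ and the mean value property give $\Ex\int V\mu_h\geq\eps\|S_d\|_2^2/3r$. Thus (\ref{repl}) yields
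\[
\tfrac13\eps\|S_d\|_2^2\leq\nu\|S_{d/4}\|_2+Cd^{-6}\big(\eps^2\|S_d\|_2^2+\nu^2\big).
\]
Choose $\eps=cd^6$. The finite number $\Sigma=\sup_dd^{12}\|S_d\|_2/\nu$ then satisfies $\Sigma^2\leq C(\Sigma+1)$.
\end{proof}

When their kinetic energy is small, the outer electrons collect near the inner boundary, as on a conductor.

\begin{lem}[Contraction]\label{contract}
In the situation of Lemma \ref{screen}, suppose that
\begin{equation}\label{small}
r\delta+\nu(1+1/r)+r\,\Ex\big[m(r)\,\tau(m(r)/r^3)\big]\leq\eta\nu^2
\end{equation}
for some $\eta\leq c$. Then $\|m(r(1+\eta^{1/210}))\|_2\leq\nu/100$.
\end{lem}

\begin{proof}
Put $d=\eta^{1/210}$, $t=d^{30}$ and $h=tr$. Between the radii $r(1+d/4)$ and $r(1+d/2)$ there are $cd/t$ disjoint shells of thickness $3h$. By Lemma \ref{screen}, we can choose one of them, $\{b-2h\leq|x|<b+h\}$, whose number $n'$ of electrons satisfies $\Ex[n'S_{d/8}]\lesssim td^{-13}\nu^2$. Let $\chi$ rise from $0$ at $b-2h$ to $1$ at $b-h$. The marked electrons in this shell contribute at most $Ctd^{-13}\nu^2/r$ to $\Ex\sum_{\rm marked}V(x_i)$.

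Let $\mu$ be the balayage onto the sphere $|x|=b$ of the electrons with $|x_i|\geq b+h$. Its mass is at most $2m(r)$. Since $V$ is harmonic for $|x|>b-h$, the integral $\int V\mu_h$ equals the sum of $V(x_i)$ over these electrons. By the method of images,
\[
D(\mu_h,\mu_h)\leq D(\mu,\mu)=\frac12\sum_{i,j}\Big(|x_i-x_j|^2+\frac{(|x_i|^2-b^2)(|x_j|^2-b^2)}{b^2}\Big)^{-1/2}.
\]
The diagonal terms add up to at most $Cm(r)/h$. Each other term is smaller than $|x_i-x_j|^{-1}$. If $|x_i|,|x_j|\geq r(1+d)$, it is smaller by at least $cd^2r/(|x_i||x_j|)$. Inserting this into (\ref{repl}) and using (\ref{small}), we get
\[
d^2\|m(r(1+d))\|_2^2\lesssim(td^{-13}+t^{-6}\eta)\nu^2\lesssim d^{17}\nu^2 .\qedhere
\]
\end{proof}

\begin{cl}[A bound independent of $Z$]\label{universal}
In every $\delta$-state, $\|m(r)\|_2\lesssim r^{-3}+\sqrt\delta$ for $r\leq1$.
\end{cl}

\begin{proof}
Let $K\leq N$ be the best constant for the given state. If $K$ is large, Lemma \ref{contract} applies for each $r\leq1$, with $\nu=3K(r^{-3}+\sqrt\delta)$ and $\eta=CK^{-1/3}$. It shows that $24K/100$ is also an admissible constant, which is absurd.
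\end{proof}

\subsection{The number of outer electrons}

\begin{proposition}[The radius of the atom]\label{radius}
There is $R_1\in[R,CR]$ such that, in the state $\Psi$,
\begin{gather}
\Ex\,n(r)\lesssim r^{-3}\quad\text{for }r\leq R_1,\qquad\Ex\,n(R_1)\lesssim1/R,\label{rad1}\\
\Ex\sum_{i\neq j,\ |x_i|,|x_j|\geq R_1}\frac{|x_i|}{|x_i-x_j|}\lesssim R^{-2}.\label{rad2}
\end{gather}
\end{proposition}

\begin{proof}
We first pass from $m$ to $n$ by Lieb's argument \cite{L84}. Let $r\leq C$, and let $\nu$ be as in Lemma \ref{screen}. Let $\chi$ rise from $0$ at $3r$ to $1$ at $4r$, and put $F^2=\chi^2|x|/(1+\eps|x|)$. Then $\langle F(x_i)\Psi,(H_N-E(N))F(x_i)\Psi\rangle=\Ex|\nabla F(x_i)|^2$. We use $H_{N-1}\geq E(N)$ and $T\geq0$, sum over $i$, and let $\eps\to0$. With $\tilde n=\sum_i\chi(x_i)^2$, the result is
\[
\Ex\sum_{i\neq j}\frac{\chi(x_i)^2\chi(x_j)^2|x_i|}{|x_i-x_j|}\leq\Ex[S_1\tilde n]+\frac Cr\,\Ex\,m(r)\lesssim\nu\|\tilde n\|_2+\nu^2 .
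\]
By the triangle inequality, the sum on the left is at least $(\tilde n^2-\tilde n)/2$. Hence the left side and $\|n(4r)\|_2^2$ are at most $C\nu^2$. With Corollary \ref{universal} this proves the first part of (\ref{rad1}), and it proves the whole proposition for bounded $B$. For large $B$ it remains to find $r\in[R,CR]$ with $\|m(r)\|_2\lesssim1/R$.

Let $Y=X+\ell\xi$ with $\ell=RB^{-1/100}$, and define $m^Y$ like $m$, with $Y$ in place of $X$. For $r\geq R/2$ we have $m(r+2\ell)\leq2m^Y(r)$ and $m^Y(r+2\ell)\leq2m(r)$. We claim that
\begin{equation}\label{tail}
\Pb(m^Y(R)>\lambda)\leq\lambda^{-10}\qquad\text{for }\lambda\geq C_0B^2R^5 .
\end{equation}
If $B^2R^5=Z$, this follows from $N\lesssim Z$. Otherwise $B^2R^5=R^{-3}$. If (\ref{tail}) failed, Lemma \ref{observe} would give a $\delta$-state with $\delta\lesssim\lambda$ and $m(R-2\ell)\geq\lambda/2$. For large $C_0$ this contradicts Corollary \ref{universal}.

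Put $r_0=KR$ and $\lambda_k=2^{1-k}C_0KB^2R^5$. Let $k_*\geq0$ be the first index with $\lambda_k\leq K/R$. For $k<k_*$ define
\[
\eta_k=C\Big(\frac{\lambda_k}{B^2r_0^5}+\frac1{\lambda_kr_0}\Big),\qquad r_{k+1}=r_k(1+3\eta_k^{1/210}).
\]
The two terms in brackets are geometric sequences, bounded by $2C_0K^{-4}$ and $K^{-2}$. We fix $K$ so large that all $\eta_k$ are small and $r_{k_*}\leq2r_0$. Also $\eta_k\geq(B^2r_0^6)^{-1/2}\geq cB^{-1/4}$, so that $\ell\ll\eta_k^{1/210}r_k$ for large $B$.

Suppose that the event
\[
A_k=\{m^Y(r_k)\leq\lambda_k/2,\ m^Y(r_{k+1})>\lambda_{k+1}/2\}
\]
has probability at least $B^{-10}$. Conditioning on it gives a $\delta$-state with $\delta\leq B^{1/10}R^{-2}$. In this state, $m(r_k+2\ell)\leq\lambda_k$ and $m(r_{k+1}-2\ell)\geq\lambda_k/8$ almost surely. Since $\lambda_k\geq KB^{1/4}$, Lemma \ref{contract} applies with $r=r_k+2\ell$, $\nu=2\lambda_k$ and $\eta=\eta_k$. It gives $\|m(r_{k+1}-2\ell)\|_2\leq\lambda_k/25$, a contradiction. So $\Pb(A_k)<B^{-10}$.

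We always have $m^Y(r_{k_*})\leq2Km^Y(R)$. If $m^Y(R)\leq C_0B^2R^5$ and no $A_k$ occurs, then $m^Y(r_{k_*})\leq K/R$. Since $\lambda_0\lesssim B^{3/4}$ and $k_*\lesssim\ln B$, (\ref{tail}) gives $\|m^Y(r_{k_*})\|_2\lesssim1/R$. We take $r=r_{k_*}+2\ell$.
\end{proof}

\section{Overscreening}\label{secover}

\begin{proposition}[The charge inside the atom]\label{inside}
In the state $\Psi$ we have $N-\Ex\,n(R_1)\leq Z+CRW$.
\end{proposition}

The proof occupies this section. We may assume $N\geq Z$.

\subsection{The scales of the induction}

We use four absolute constants, chosen in the order $L,\Lambda,\kappa,K$. Of these, $\kappa$ is small and the others are large. Except in the proof of Lemma \ref{low}, constants may depend on $L$ and $\Lambda$. The symbol $o(1)$ refers to $K\to\infty$, and is uniform in $Z$, $B$ and the step of the induction.

To a level $M\geq KW$ of the potential we attach a cell size $a$ and a noise amplitude $\ell$:
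\[
a(M)=\min\{M^{-0.3},B^{-1/3}\},\qquad\ell(M)=M^{-0.51}.
\]
From (\ref{RW}) one checks that $a\leq R$ and
\begin{equation}\label{scales}
\frac1{Ma^2}+\frac{a^2P(M)}{M^2}=o(1),\qquad\frac\ell a\leq M^{-0.01},\qquad\frac{R^2}{a^3}\leq M^{0.9}.
\end{equation}
Define $M_1$ by $Z=\Lambda M_1a(M_1)$. If $M_1<KW$, then $N\lesssim Z\lesssim KW^{1/2}\lesssim KRW$, and there is nothing to prove. Otherwise let $M_k=L^{1-k}M_1$ for $1\leq k\leq J$, where $J$ is the last index with $M_J\geq KW$. Write $a_k=a(M_k)$ and $\ell_k=\ell(M_k)$. Then $Z\geq\Lambda M_ka_k$ and $a_{k-1}\leq a_k\leq L^{0.3}a_{k-1}$.

We observe the positions through the Markov chain
\[
Y^0=X,\qquad Y^k=Y^{k-1}+\ell_k\xi^k,
\]
where the $\xi^k$ are noises. Let $\Ex_k$ be the conditional expectation given $Y^k$, and let $n_k(x,r)$ count the points $Y_i^k$ in $\Ba(x,r)$. For $k\leq j$ we have $|Y_i^k-Y_i^j|\leq4\ell_j=o(1)a_j$. All events below are invariant under permutations of the particles.

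Let $v_a=g_a^2*|x|^{-1}\leq\min\{|x|^{-1},C/a\}$, and define
\[
\phi^a(x)=\frac Z{|x|}-\sum_{|x_i|<R_1}v_a(x-x_i),\qquad\psi_k=\Ex_k\phi^{a_k}.
\]
By Newton's theorem, $\phi^a$ is increasing in $a$. We want to show that $\psi_k\geq-M_k$ with high probability. To carry out the induction we also need that $\psi_k$ is large on the {\it dense set}
\[
\Dd_k=\{x:\ n_k(x,10a_k)>M_ka_k\}.
\]
Let the {\it defect} $d_k$ be the smallest non-negative number such that
\begin{equation}\label{defect}
\psi_k\geq L^2M_k\one_{\Dd_k}-M_k-d_k\qquad\text{on }\R^3\setminus\{0\}.
\end{equation}
It is a bounded function of $Y^k$. We will prove that
\begin{equation}\label{ind}
\Ex\,d_k\leq M_k^{-2}\qquad\text{for }1\leq k\leq J .
\end{equation}
This implies $\Ex\,\phi^{a_J}\geq-2M_J\geq-2LKW$. Averaging over the sphere of radius $2R_1$ then gives Proposition \ref{inside}.

In step $j$ we abbreviate $M=M_j$, $a=a_j$, $\ell=\ell_j$ and $\psi=\psi_j$. {\it Grid points} are points of $(a/2){\mathbb Z}^3$. For a grid point $y$, we let $\chi$ be a cutoff that equals one on $\Ba(y,a)$ and is supported in $\Ba(y,2a)$, with derivatives on the scale $a$.

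Two facts will be used in every step. First, conditioning on an event of $Y^j$ with probability at least $M^{-30}$ gives a $\delta$-state with
\begin{equation}\label{cost}
\delta\lesssim M^{1.025},
\end{equation}
by Lemma \ref{observe}. Second, let $G_{\rm far}$ be the event that $n_j(y,a)\leq1$ for all $|y|>3M^6$. If it fails, the sum in (\ref{rad2}) is at least $M^6$. Since $R^{-2}\leq M$, this has probability at most $CM^{-5}$. There are at most $M^{20}$ grid points with $|y|\leq3M^6$.

\subsection{The first step}

Let $j=1$, so that $N\lesssim Z\lesssim Ma$. Suppose that the event $\{n_1(y,0.9a)>\kappa Ma\}$ has probability at least $M^{-30}$. In the conditioned state we use (\ref{repl}) with $\mu=0$ and $V\leq Z/|x|$. We also use (\ref{LT}) with the potential $(M+Z/|x|)\one_{\Ba(y,2a)}$. By (\ref{scales}) and (\ref{cost}),
\[
\kappa M^2a\lesssim M^{1.025}+Na^{-2}+a^3P(M)=o(1)M^2a,
\]
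which is false for large $K$.

Hence, outside an event of $Y^1$ with probability $CM^{-5}$, every ball of radius $ta\geq a$ contains at most $C\kappa t^3Ma$ points of $X$ or of $Y^1$. The potential of the electrons is then at most $C(\kappa t^3+1/t)M$ for every $t\geq1$. For small $\kappa$ we get $\psi_1\geq-M$ and $\Dd_1=\emptyset$, so $d_1=0$. Since always $d_1\lesssim M$, (\ref{ind}) holds for $k=1$.

\subsection{Points of low potential}

Now let $j\geq2$, and assume (\ref{ind}) for $k<j$. Write $M'=LM$ and $a'=a_{j-1}$. By Markov's inequality, the event
\[
G=\Big\{\sum_{1\leq k<j}\Ex_jd_k/M_k\leq1\Big\}
\]
satisfies $\Pb(G^c)\leq2L^{-3}M^{-3}$. The set $\Dd'=\{x:n_j(x,9a')>M'a'\}$ is determined by $Y^j$ and contained in $\Dd_{j-1}$. By the Markov property and (\ref{defect}),
\begin{equation}\label{inherit}
\psi\geq\Ex_j\phi^{a'}=\Ex_j\psi_{j-1}\geq L^2M'\one_{\Dd'}-M'-\Ex_jd_{j-1}.
\end{equation}
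We call a point $x$ {\it low} if $\psi(x)\leq L^2M$.

\begin{lem}[Regularity near low points]\label{low}
If $L$ and then $\Lambda$ are large, there is $C_1=C_1(L)$ such that on $G$ every low point $x$ satisfies
\[
|x|\geq100a,\qquad n_j(x,50a)\leq C_1Ma,\qquad|\psi|+a|\nabla\psi|\leq C_1M\ \text{ on }\Ba(x,50a).
\]
\end{lem}

\begin{proof}
Let $f=\Ex_j\phi^{a'}+2M'$. Then $f\geq L^2M'\one_{\Dd'}$ and $f(x)\leq(L+2)M'$. Let $\Dd''=\{x':n_j(x',8a')>M'a'\}$. Outside this set, $\Delta f\leq CM'/a'^2$. Its $a'$-neighborhood lies in $\Dd'$, so $t=\min\{\dist(x,\Dd''),200a\}$ is at least $a'$.

If $t<200a$, then $\Ba(x,t)\cap\Dd'$ has volume at least $ca'^3$. The mean value inequality on $\Ba(x,t)$ then gives
\[
L+2\geq cL^2(a'/t)^3-C(t/a')^2\geq cL^{1.1}-CL^{0.6},
\]
which is false for large $L$. So $t=200a$, and a covering gives $n_j(x,190a)\leq C(L)Ma$.

If $|x|<100a$, Green's representation in $\Ba(x,200a)$ gives $f(x)\geq Z/200a-CL^{0.6}M'$. Since $Z\geq\Lambda Ma$, this is impossible for large $\Lambda$. Finally, apply (\ref{harnack}) to $\psi+2M'\geq0$ on $\Ba(x,100a)$.
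\end{proof}

\subsection{The estimate for one cell}

The energy gained by removing electrons involves $\phi^a$ at the true positions. We must express it through $\psi$ at the observed positions, although the fluctuations of $\phi^a$ are not controlled. The next lemma does this by going through all earlier steps.

\begin{lem}[Passage to the observed potential]\label{telescope}
Let $|y|\geq10a$ and $n=n_j(y,5a)$. Let $A\subset G$ be an event of $Y^j$ with $\Pb(A)\geq M^{-30}$, on which $n\leq C_1Ma$ and $\psi(y)\leq C_1M$. Then
\begin{equation}
\Big|\,\Ex\Big[\sum_i(\chi^2\phi^a)(x_i)-\sum_i(\chi^2\psi)(Y_i^j)\,\Big|\,A\Big]\Big|\leq o(1)M\,\Ex[n\,|\,A]+1 .
\end{equation}
\end{lem}

\begin{proof}
For $0\leq k\leq j$ put $\phi_k=\Ex_k\phi^a$ and $w_k=\chi^2\phi_k$. With $M_0=M_1$ and $d_0=0$, we have $\phi_k\geq-CM_k-d_k$ for $k<j$. Let $\omega_k=\phi_k(y)+(C+1)M_k+d_k\geq M_k$. The event $A_k=\{n_k(y,4.5a)\leq C_1Ma\}$ contains $A$. On $A_k$ we have $|\Delta\phi_k|+a|\nabla\Delta\phi_k|\lesssim M/a^2$ in $\Ba(y,3a)$. So (\ref{harnack}) gives
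\begin{equation}\label{wk}
a|\nabla w_k|+a^2|\nabla^2w_k|\lesssim\omega_k\qquad\text{on }A_k .
\end{equation}
We need two bounds on $\omega_k$:
\begin{equation}\label{om}
\Ex_j\omega_k\lesssim M_k\ \text{ on }A,\qquad\Ex\,\omega_k\lesssim MM_k .
\end{equation}
The first follows from $\Ex_j\phi_k=\psi$ and $A\subset G$. For the second, note that $\Ex\,\phi^a+2M'$ is non-negative by (\ref{inherit}), and subharmonic away from the origin. Since $N\geq Z$, the mean of $\Ex\,\phi^a$ over any sphere $|x|=r\geq2a$ is at most $\Ex\,n(a)/a\lesssim a^{-4}\leq M^2$, by (\ref{rad1}). The mean value inequality on $\Ba(y,|y|/2)$ gives $\Ex\,\phi^a(y)\lesssim M^2$.

By the Markov property, $\Ex[\one_A\sum_iw_k(Y_i^{k+1})]=\Ex[\one_A\sum_iw_{k+1}(Y_i^{k+1})]$. We therefore have to estimate the sum over $k<j$ of
\[
I_k=\Ex\Big[\one_A\sum_i\big(w_k(Y_i^{k+1})-w_k(Y_i^k)\big)\Big].
\]
At most $n$ indices $i$ contribute. By (\ref{wk}) and (\ref{om}), $|I_{j-1}|\lesssim(\ell/a)M\,\Ex[\one_An]$. For $k\leq j-2$ we expand in $\ell_{k+1}\xi^{k+1}$, and use
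\begin{equation}\label{summable}
\sum_{k<j}\ell_{k+1}^2M_k\lesssim M^{-0.02}=\ell^2M .
\end{equation}
The second order remainders add up to at most $C(\ell/a)^2M\,\Ex[\one_An]$.

In the first order term, $w_k$ and $Y^k$ are independent of $\xi^{k+1}$ and $\xi^j$. The event $A$ depends on these two noises only through $\ell_{k+1}\xi^{k+1}+\ell\xi^j$. Put $\beta(t)=q(t)^{-1}\int_t^1t'q(t')dt'\in[0,1]$. Integrating by parts in $\xi^{k+1}$ and then in $\xi^j$, as in Stein's identity, turns this term into
\[
\frac{\ell_{k+1}^2}\ell\,\Ex\Big[\one_A\sum_i\sum_{\alpha=1}^3\partial_\alpha w_k(Y_i^k)\,\beta(\xi^{k+1}_{i\alpha})\,s(\xi^j_{i\alpha})\Big].
\]
By (\ref{wk})--(\ref{summable}), the terms with $|s|\leq M^{0.001}$ contribute at most $CM^{0.001}(\ell/a)M\,\Ex[\one_An]$ in total. This is $o(1)M\,\Ex[\one_An]$.

In the other terms we replace $\one_A$ by $\one_{A_k}$, which is independent of $\xi^j$, and use the second bound in (\ref{om}). Their total is at most $CM^3\,\Ex[|s|\one(|s|>M^{0.001})]$. Since $s$ has all moments, this is less than $M^{-30}\leq\Pb(A)$ for large $K$.
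\end{proof}

\begin{cl}[The number of electrons in a cell]\label{cell}
Let $y$ be a grid point with $|y|\geq10a$, and let $n=n_j(y,5a)$. Let $C_2$ be a fixed constant. If $\kappa$ is small and then $K$ is large, the following events have probability less than $M^{-30}$:
\begin{enumerate}
\item[(a)] $G$ occurs, $n\leq C_1Ma$, $\psi\leq C_1M$ on $\Ba(y,2a)$, and $n_j(y,a)>\kappa Ma$.
\item[(b)] $G$ occurs, $n\leq C_2\kappa Ma$, $\psi\leq-M/4$ on $\Ba(y,2a)$, and $n_j(y,a)>\sqrt\kappa\,n+M^{0.03}$.
\end{enumerate}
\end{cl}

\begin{proof}
Suppose that one of these events, $A$, has probability at least $M^{-30}$. In the conditioned state we apply (\ref{repl}) with $\mu=0$. At most $n$ electrons are marked, so $V\leq\phi^a+Cn/a$. We bound the kinetic energy by (\ref{LT}) with the potential $U\one_{\Ba(y,2a)}$, where $0\leq U\leq C(\kappa)M$. Lemma \ref{telescope}, (\ref{scales}) and (\ref{cost}) give
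\begin{multline*}
\Ex\Big[\sum_i\chi(Y_i^j)^2\big(U-\psi(Y_i^j)\big)\,\Big|\,A\Big]\\
\leq CM^{1.025}+Ca^3P(U)+\Ex\big[Cn^2/a+o(1)Mn\,\big|\,A\big].
\end{multline*}
In case (a) choose $U=(C_1+\kappa^{-2})M$. The left side is at least $\kappa^{-1}M^2a$, and the right side is at most $(C+o(1))M^2a$. In case (b) choose $U=0$. The left side is at least $\frac14M(\sqrt\kappa\,\Ex[n|A]+M^{0.03})$, and the right side is at most $CM^{1.025}+(C\kappa+o(1))M\,\Ex[n|A]$. Both cases are contradictory.
\end{proof}

\subsection{The maximum principle}

We can now complete the induction. Suppose that $G$ and $G_{\rm far}$ occur, and that no event of Corollary \ref{cell} occurs for $|y|\leq3M^6$. By $G_{\rm far}$, none occurs for larger $|y|$ either. We show that $d_j=0$.

Let $x$ be low. By Lemma \ref{low} and (a), all grid points within distance $30a$ of $x$ satisfy $n_j(y,a)\leq\kappa Ma$. Hence
\begin{equation}\label{sparse}
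n_j(x,25a)\leq C_2\kappa Ma
\end{equation}
with an absolute constant $C_2$. For small $\kappa$ it follows that $x\notin\Dd_j$. Thus $\psi>L^2M$ on $\Dd_j$, and it remains to prove $\psi\geq-M$.

Let $F=\{\psi\geq-M/4\}\cup\{0\}$ and $\Omega=\{\psi<-M/2\}$. The set $\Omega$ is bounded and open. Let $Q(t)$ be the maximum of $n_j(y,a)$ over the grid points with $\dist(y,F)\geq t$. For $t>0$ these points are low, so $Q(t)\leq\kappa Ma$. For $t>6a$, (\ref{sparse}) and (b) give
\[
Q(t)\leq C\sqrt\kappa\,Q(t-6a)+M^{0.03}\leq\tfrac12Q(t-6a)+M^{0.03}.
\]
Away from the origin, $\Delta\psi(x)\lesssim a^{-3}n_j(x,2a)$, and $\Delta\psi=0$ for $|x|>2R_1$. Therefore, in $\Omega$,
\[
\Delta\psi\leq C\kappa Ma^{-2}e^{-\dist(x,F)/10a}+CM^{0.03}a^{-3}\one(|x|\leq2R_1).
\]
The Newton potential of the last term is at most $CM^{0.03}R^2a^{-3}=o(1)M$. Subtract it from $-\psi-M/2$. By Lemma \ref{low}, the points of $\partial F$ have distance at least $a/4C_1$ from $\Omega$. Lemma \ref{absorb}, with the set $\partial F$, now gives
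\[
-\psi-M/2\leq(C\kappa+o(1))M\leq M/2\qquad\text{in }\Omega .
\]
So $d_j=0$ outside an event of probability at most $2L^{-3}M^{-3}+CM^{-5}$.

On that event we still have $d_j\leq\Ex_jd_{j-1}+2L^2M$, by (\ref{inherit}). Consequently
\[
\Ex\,d_j\leq\big(L^{-2}+4L^{-1}+o(1)\big)M^{-2}\leq M^{-2}.
\]
This proves (\ref{ind}), and with it Proposition \ref{inside}. \qed

\section{The critical particle number}\label{seccrit}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{upper}]
For $B\leq Z^3$, Propositions \ref{radius} and \ref{inside} give $N_c\leq Z+CRW+C/R$. Here $R^2W\geq1$ and $RW\asymp1+\min\{B^{5/12},Z^{1/5}B^{4/15}\}$. For $B\geq Z^3$, the minimum equals $Z(B/Z^3)^{4/15}$, and the theorem follows from (\ref{seir}).
\end{proof}

\subsection{The lower bound}

Let $4Z^2\leq B\leq Z^3$, so that $R=Z^{1/5}B^{-2/5}$. A charge $RW$ on the atom has electrostatic energy of order $RW^2$. We have to compare the many-body problem with density matrix theory to a higher precision than this. The method is that of \cite{LSYa}, with sharper error terms.

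\begin{proposition}[Comparison of the densities]\label{compare}
The density $\rho_\Psi$ of a ground state with $N=N_c$ satisfies
\[
D(\rho_\Psi-\rho^{\rm DM},\rho_\Psi-\rho^{\rm DM})\lesssim ZB^{1/2}+Z^{4/3}/R\lesssim Z^{-1/15}RW^2 .
\]
\end{proposition}

\begin{proof}
The second inequality follows from $B\geq Z^2$. Put $w(x)=Z|x|^{-1}(1+B|x|^2)^{-1}$. Since $Z\leq B^{1/2}$,
\begin{equation}\label{werr}
\int w\rho\lesssim ZB^{1/2}\qquad\text{whenever }0\leq\rho\lesssim B\big(\sqrt{Z/|x|}+1/|x|\big).
\end{equation}
By (\ref{crude}) this applies to $\rho^{\rm DM}$.

{\it Upper bound on the energy.} For $y\in\R^2$, let $\Pi_y$ project onto the spin-down coherent state of the lowest Landau level centered at $y$. Then $\gamma=\int\Pi_y\otimes\Gamma_y\,d^2y$ satisfies $0\leq\gamma\leq1$ and has the same kinetic energy as $\Gamma$. Its density is the transverse convolution of $\rho^{\rm DM}$ with $(B/2\pi)\exp(-B|\xp|^2/2)$. This convolution does not increase $D$, and it changes $Z/|x|$ by at most $Cw$. Using a mixture of Slater determinants as in Lemma \ref{replace}, we get
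\begin{equation}\label{eup}
E(N_c)\leq E^{\rm DM}+CZB^{1/2}.
\end{equation}

{\it Confinement to the lowest Landau band.} Let $\Pi_0$ project onto this band and let $\Pi_>=1-\Pi_0$. Write $\Phi^{\rm DM}=\Phi_1+\Phi_2$ with $\Phi_1=Z(|x|^{-1}-B^{1/2})_+\leq2w$. From (\ref{crude}) and $\int\rho^{\rm DM}\lesssim Z$, the gradient of $\rho^{\rm DM}*|x|^{-1}$ is at most $CB(\sqrt{ZR}+1+[\ln(R/|x|)]_+)$. Hence
\[
B^{-2}|\nabla\Phi_2|^2\lesssim w+B^{1/2}.
\]
The transverse part of $T$ vanishes on the range of $\Pi_0$ and is at least $2B$ on the range of $\Pi_>$. For $f=\Pi_0f$ this gives $2B\|\Pi_>\Phi_2f\|^2\leq\int|\nabla\Phi_2|^2|f|^2$. Also $\Phi_1\leq2\Pi_0\Phi_1\Pi_0+2\Pi_>\Phi_1\Pi_>$. By the Schwarz inequality,
\begin{multline*}
T-\Phi^{\rm DM}\geq\Pi_0\big(-\partial_z^2-\Phi^{\rm DM}-Cw-CB^{1/2}\big)\Pi_0\\
+\Pi_>\big(T-2Z/|x|-B/4\big)\Pi_> .
\end{multline*}
The diamagnetic inequality gives $2Z/|x|\leq(T+B)/4+4Z^2$. So the last term is non-negative for $B\geq4Z^2$.

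Let $\gamma_\Psi$ be the one-particle density matrix of $\Psi$. The kernel of $\Pi_0\gamma_\Psi\Pi_0$, restricted to equal values of $\xp$, defines an operator on $L^2(\R)$ between $0$ and $B/2\pi$. Therefore
\begin{align}
\Tr[(T-\Phi^{\rm DM})\gamma_\Psi]&\geq-\frac B{2\pi}\int\Tr[h_{\xp}-Cw]_-\,d^2\xp-CZB^{1/2}\nonumber\\
&\geq-\frac B{2\pi}\int\Tr[h_{\xp}]_-\,d^2\xp-CZB^{1/2}.\label{conf}
\end{align}
In the last step we used (\ref{werr}). It applies to the negative spectral projections of $h_{\xp}-Cw$ by Lemma \ref{oned}(a).

{\it Lower bound on the energy.} The Lieb--Oxford inequality \cite{LO} bounds the repulsion from below by $D(\rho_\Psi,\rho_\Psi)-C\int\rho_\Psi^{4/3}$. With (\ref{dual}) and (\ref{conf}) this gives
\[
E(N_c)\geq E^{\rm DM}+D(\rho_\Psi-\rho^{\rm DM},\rho_\Psi-\rho^{\rm DM})-CZB^{1/2}-C\int\rho_\Psi^{4/3}.
\]
From $E(N_c)\leq0$ and (\ref{LT}) we get
\[
\int\rho_\Psi\tau(\rho_\Psi)\lesssim\Tr[T\gamma_\Psi]\lesssim\frac{NZ}R+\int_{|x|<R}P(Z/|x|)\lesssim\frac{Z^2}R .
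\]
The function $\rho^{1/3}/\tau(\rho)$ is decreasing, and $\tau(Z/R^3)=Z/R$. Splitting at $\rho_\Psi=Z/R^3$ therefore gives $\int\rho_\Psi^{4/3}\lesssim Z^{4/3}/R$. Comparison with (\ref{eup}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The upper bound is contained in Theorem \ref{upper}. The function $\min\{1,R'/|x|\}$ is the potential of a charge $R'$ spread over the sphere of radius $R'$. By the Schwarz inequality for $D$ and Proposition \ref{compare},
\[
\Big|\int(\rho_\Psi-\rho^{\rm DM})\min\{1,R'/|x|\}\Big|\lesssim Z^{-1/30}RW .
\]
Together with (\ref{dmexcess}) this yields
\[
N_c\geq\int\rho_\Psi\min\{1,R'/|x|\}\geq Z+(c-CZ^{-1/30})\,Z^{1/5}B^{4/15}.
\]
The hypothesis $4Z^2\leq B\leq c'Z^3$ forces $Z\geq4/c'$. For small $c'$ the bracket is at least $c/2$.
\end{proof}

\begin{thebibliography}{LSST88}
\bibitem[AHS81]{AHS} J.E. Avron, I.W. Herbst, B. Simon, {\it Schr\"odinger operators with magnetic fields III. Atoms in homogeneous magnetic field}, Commun. Math. Phys. {\bf 79}, 529--572 (1981).
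\bibitem[BS00]{BS} B. Baumgartner, R. Seiringer, {\it Atoms with bosonic ``electrons'' in strong magnetic fields}, arXiv:math-ph/0007007.
\bibitem[FS90]{FS} C. Fefferman, L.A. Seco, {\it Asymptotic neutrality of large ions}, Commun. Math. Phys. {\bf 128}, 109--130 (1990).
\bibitem[HS00]{HS} C. Hainzl, R. Seiringer, {\it A discrete density matrix theory for atoms in strong magnetic fields}, arXiv:math-ph/0010005.
\bibitem[I12]{Iv} V. Ivrii, {\it Asymptotics of the ground state energy of heavy molecules and related topics. II}, arXiv:1210.1329.
\bibitem[JY96]{JY} K. Johnsen, J. Yngvason, {\it Density-matrix-functional calculations for matter in strong magnetic fields: Ground states of heavy atoms}, Phys. Rev. A {\bf 54}, 1936 (1996).
\bibitem[K70]{Kad} B.B. Kadomtsev, {\it Heavy atom in an ultrastrong magnetic field}, Sov. Phys. JETP {\bf 31}, 945--947 (1970).
\bibitem[L84]{L84} E.H. Lieb, {\it Bound on the maximum negative ionization of atoms and molecules}, Phys. Rev. A {\bf 29}, 3018--3028 (1984).
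\bibitem[LO81]{LO} E.H. Lieb, S. Oxford, {\it Improved lower bound on the indirect Coulomb energy}, Int. J. Quantum Chem. {\bf 19}, 427--439 (1981).
\bibitem[LSST88]{LSST} E.H. Lieb, I.M. Sigal, B. Simon, W. Thirring, {\it Approximate neutrality of large-$Z$ ions}, Commun. Math. Phys. {\bf 116}, 635--644 (1988).
\bibitem[LSY94a]{LSYa} E.H. Lieb, J.P. Solovej, J. Yngvason, {\it Asymptotics of heavy atoms in high magnetic fields: I. Lowest Landau band regions}, Commun. Pure Appl. Math. {\bf 47}, 513--591 (1994).
\bibitem[LSY94b]{LSYb} E.H. Lieb, J.P. Solovej, J. Yngvason, {\it Asymptotics of heavy atoms in high magnetic fields: II. Semiclassical regions}, Commun. Math. Phys. {\bf 161}, 77--124 (1994).
\bibitem[N10]{Nam} P.T. Nam, {\it New bounds on the maximum ionization of atoms}, arXiv:1009.2367.
\bibitem[O26]{OAI} OpenAI, {\it Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint (September 2026), github.com/openai/math.
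\bibitem[P63]{Pl} \AA. Pleijel, {\it On a theorem by P. Malliavin}, Israel J. Math. {\bf 1}, 166--168 (1963).
\bibitem[SSS90]{SSS} L.A. Seco, I.M. Sigal, J.P. Solovej, {\it Bound on the ionization energy of large atoms}, Commun. Math. Phys. {\bf 131}, 307--315 (1990).
\bibitem[S01]{S01} R. Seiringer, {\it On the maximal ionization of atoms in strong magnetic fields}, J. Phys. A {\bf 34}, 1943--1948 (2001).
\bibitem[So03]{Sol} J.P. Solovej, {\it The ionization conjecture in Hartree--Fock theory}, Ann. of Math. {\bf 158}, 509--576 (2003).
\end{thebibliography}

\end{document}
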